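\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\per}{\mathsf{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}

\title{On the Prym map for \'etale covers of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

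\begin{document}

\begin{abstract}
We study the Prym map for \'etale covers with arbitrary monodromy of curves of any genus $g\geq 2$. When the degree exceeds an absolute constant, we show that the polarized Prym variety of a general cover of any topological type determines the base curve. We deduce that the Prym map is generically injective for every type of large prime degree, and for almost all covers as the degree grows. The main point is that the image of the Prym map distinguishes smooth covers from nodal ones. Because of this, two branches of the Prym map differ by an automorphism of Teichm\"uller space, and Royden's theorem applies.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon C\to D$ be a connected \'etale cover of degree $d$ of a smooth complex projective curve of genus $g\geq 2$. Its \emph{Prym variety}
\[
\operatorname{Prym}(C\to D)=\operatorname{Ker}^0\left[\operatorname{Nm}(f)\colon JC\lra JD\right]
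\]
has dimension $(d-1)(g-1)$ and inherits a polarization from $JC$. The moduli space of these covers has one irreducible component $\RR$ for each topological type. Each component is finite over $\mathcal M_g$ and carries a \emph{Prym map}
\[
\operatorname{Pr}\colon \RR\lra \mathcal A,\qquad [C\to D]\mapsto[\operatorname{Prym}(C\to D)]
\]
to a moduli space of polarized abelian varieties. The Torelli problem asks whether this map is generically injective.

For double covers this holds when $g\geq 7$, by Friedman--Smith \cite{FS} and Kanev \cite{Ka}, and it fails for $g\le 6$, see \cite{DS}. For cyclic covers, the differential was studied by Lange and Ortega \cite{LO}. Agostini \cite{Ag} showed that for $g=2$ and $d\geq 6$ it fails to be injective exactly at the bielliptic covers. Torelli theorems for cyclic covers of hyperelliptic curves followed \cite{NOS,BNOS,Sh}, and Bor\'owka and Shatsila \cite{BS} have recently proved generic injectivity for cyclic covers in genus $g\geq 7$. These proofs start by recovering the deck group from the Prym variety, whereas most covers have no deck transformations. Landesman, Litt and Sawin \cite{LLS} proved a generic Torelli theorem for unitary local systems, but it requires the genus to be large compared with the rank.

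Here we allow any genus and any monodromy group, and we only ask that the degree be large.

\begin{thmA}
Let $g\geq 2$ and $d\geq 10^{13}$, and let $\RR$ be any component of the moduli space of \'etale covers of degree $d$ of curves of genus $g$. If $[C\to D]\in\RR$ is general and $[C'\to D']\in\RR$ has an isomorphic polarized Prym variety, then $D'\cong D$.
\end{thmA}

What remains of the Torelli problem is to tell apart finitely many covers of the same curve. We do this in the following cases.

\begin{thmB}
Let $g\geq 2$.
\begin{enumerate}
\item If $d\geq 10^{13}$ is prime, the Prym map is generically injective on every component.
\item Among the subgroups of index $d$ of the fundamental group of a surface of genus $g$, consider those that define a component on which the Prym map is generically injective. Their proportion tends to $1$ as $d\to\infty$.
\end{enumerate}
\end{thmB}

We have made no effort to optimize the constant. We do not prove generic injectivity on every component when $d$ is composite: there we have Theorem A and the criterion of Proposition \ref{prop:criterion}.

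The usual way to recover $D$ is to look for the tangent vectors of lowest rank to the image of the Prym map, which should be the Schiffer variations. This breaks down in small genus: for $g=2$ these have rank up to $d-1$, the dimension of the Prym variety. We argue globally instead. If the Prym map is not generically injective, it defines a correspondence of $\RR$ with itself. We prove that this correspondence is finite and \'etale on both sides, so that it comes from an automorphism of Teichm\"uller space. By Royden's theorem \cite{Ro}, this is a mapping class.

Two things have to be controlled, both in codimension one. The first is ramification. We show in Section \ref{sec:smooth} that the only ramification divisors of the Prym map are bielliptic loci in genus two, as in \cite{Ag}, and loci of hyperelliptic covers in genus three. The second is that a divisor of smooth covers might have the same Prym varieties as a divisor of nodal covers. We show in Section \ref{sec:nodal} that smoothing the node would then leave most holomorphic forms unchanged to second order, which Section \ref{sec:smooth} rules out for smooth covers. Abelian covers in genus two are treated separately in Section \ref{sec:abelian}, and the last two sections contain the proofs of the theorems.

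Section \ref{sec:smooth} builds on the relation between the rank of a deformation and the Clifford index, as developed in \cite{BGN,CFP}. Its treatment of hyperelliptic covers is a quantitative version of the local Torelli theorem of Oort and Steenbrink \cite{OS}.

\section{Background}

We refer to \cite{ACGH,BL} for the classical results on curves and abelian varieties. The genus of the covering curve is denoted by $n=d(g-1)+1$. Except in Section \ref{sec:abelian}, we assume $d\geq 10^{13}$.

\subsection{General facts on \'etale covers}
Fix a closed oriented surface $\Sigma$ of genus $g$, and set $H=H_1(\Sigma,\ZZ)$. Let $f\colon C\to\Sigma$ be a connected cover of degree $d$, with monodromy $\rho\colon\pi_1(\Sigma)\to S_d$. We identify homology and cohomology by Poincar\'e duality. The lattice of the Prym variety is
\[
\Lambda=\Lambda_f=\operatorname{Ker}\left(f_*\colon H_1(C,\ZZ)\to H\right).
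\]
Orthogonal projection $z\mapsto\bar z=z-\frac1d f^*f_*z$ maps $H_1(C,\ZZ)$ onto the dual lattice $\Lambda^*$. If $f_*$ is surjective, then $f^*H$ is saturated and $f_*$ induces an isomorphism
\begin{equation}\label{eq:disc}
\Lambda^*/\Lambda\cong H/dH .
\end{equation}
Under this isomorphism, the discriminant form is $-\frac1d$ times the intersection form.

\begin{lemma}\label{lem:torelli}
Let $f\colon C\to D$ and $f'\colon C'\to D$ be covers of the same curve, and let $w\colon H_1(C,\ZZ)\to H_1(C',\ZZ)$ be a Hodge isometry with $f'_*w=\pm f_*$. Then $w=\pm\psi_*$ for an isomorphism $\psi\colon C\to C'$ lying over an automorphism of $D$ that acts as $\pm1$ on homology.
\end{lemma}
\begin{proof}
Torelli's theorem gives $\psi$. Embed $D$ in $JD$. The maps $f'\psi$ and $\pm f$ from $C$ to $JD$ agree on homology for one choice of sign, so they differ by a translation.
\end{proof}

Let $c\subset\Sigma$ be an oriented essential simple closed curve. Let $c_1,\dots,c_k$ be the components of $f^{-1}(c)$, of degrees $e_1,\dots,e_k$. If all the $e_i$ divide $e$, then the $e$-th power of the Dehn twist about $c$ lifts to a multitwist. This acts on $\Lambda$ as $1+eN_c$, where
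\[
N_c(z)=\sum_i \frac{\langle z,c_i\rangle}{e_i}\,c_i,\qquad \langle z,N_cz\rangle=\sum_i\frac{\langle z,c_i\rangle^2}{e_i}.
\]
The \emph{dual graph} of $c$ has a vertex for each component of $f^{-1}(\Sigma\setminus c)$ and an edge for each $c_i$.

\begin{lemma}\label{lem:graph}
Suppose that $N_c=0$ on $\Lambda$. Then all the $c_i$ are orthogonal to $\Lambda$. If $c$ is separating, the dual graph is a tree. If $c$ is nonseparating, the dual graph is a cycle, and its vertices and edges all have covering degree $d/k$.
\end{lemma}
\begin{proof}
The first claim follows from the formula for $\langle z,N_cz\rangle$, and it gives $c_i=\frac{e_i}{d}f^*c$ in homology. If $c$ is separating, then so is every $c_i$. Otherwise the $c_i$ are nonzero and span a line. Thus the graph has no bridges and has first Betti number one, so it is a cycle. Each vertex then has exactly one boundary component over each side of $c$, and all the degrees agree.
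\end{proof}

\subsection{The Prym map and its derivatives}
Let $\TT$ be the Teichm\"uller space of $\Sigma$. At a point of $\TT$, the cover $f$ becomes a cover of curves $C\to D$. We write $W\subset H^0(K_C)$ for the space of forms of trace zero. Regarding $W$ as a subspace of $\Lambda_\CC$, we obtain the period map $\per\colon\TT\to\mathfrak H$ to the Siegel space of $\Lambda$. Points of $\mathfrak H$ near $W$ are graphs of maps $W\to\overline W\cong W^*$, and this gives coordinates $Z\in\operatorname{Sym}^2W^*$ centered at $W$.

We use the same letter for a class $\xi\in H^1(T_D)$ and for its pullback to $C$. With a suitable normalization of Serre duality,
\[
d\per(\xi)(\omega,\eta)=\langle\xi,\omega\eta\rangle\qquad\text{for }\omega,\eta\in W.
\]
The right hand side vanishes if $\omega\in W$ and $\eta$ is a pullback from $D$. Hence $\omega$ lies in the kernel of $d\per(\xi)$ if and only if $\xi\cdot\omega=0$ in $H^1(\OO_C)$. Equivalently, $\omega$ lifts to a section of the extension defined by $\xi$:
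\[
0\lra\OO_C\lra E_\xi\lra K_C\lra0 .
\]

\begin{remark}\label{rmk:stability}
Let $\xi\ne0$. The bundle $E_\xi$ is pulled back from $D$, and so is its Harder--Narasimhan filtration. If it is unstable, its destabilizing quotient is therefore the pullback of a line bundle of degree $m\leq g-2$. This line bundle receives a nonzero map from $\OO_D$, and $m\geq1$ because the extension does not split.

If $\xi$ annihilates $H^0(K_C^2(-F))$ for an effective divisor $F$, then $K_C(-F)\subset K_C$ lifts to $E_\xi$. When $E_\xi$ is semistable, this forces $\deg F\geq n-1$.
\end{remark}

Now take a holomorphic arc in $\TT$, with parameter $\eps$ and Kodaira--Spencer classes $\xi_\eps$, where $\xi_0=\xi\neq0$. Let $Z(\eps)$ be its image in $\mathfrak H$. For $s,t\in H^0(E_\xi)$ with images $\omega,\eta\in H^0(K_C)$, we set
\[
B(s,t)=\frac{d}{d\eps}\Big|_{\eps=0}\langle\xi_\eps,\omega_\eps\eta_\eps\rangle ,
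\]
where $\omega_\eps,\eta_\eps$ are holomorphic families of forms extending $\omega,\eta$. This symmetric form does not depend on the extensions, since $\xi\cdot\omega=\xi\cdot\eta=0$. If $\omega\in W$, then $B(s,t)=Z''(0)(\omega,\eta_W)$, where $\eta_W$ is the trace zero part of $\eta$. The next identity is a rank two form of the computation behind the Gaussian map in \cite{AC}.

\begin{lemma}\label{lem:gauss}
Let $\varphi$ be a rational function on $C$ such that $s,\varphi s,t,\varphi t\in H^0(E_\xi)$. Then, up to a universal sign,
\[
B(\varphi s,t)-B(s,\varphi t)=\langle\xi,d\varphi\cdot(s\wedge t)\rangle .
\]
\end{lemma}
\begin{proof}
The cotangent bundle of the total space of the family is a deformation of $E_\xi$. To first order, it is given by a \v Cech cocycle $\theta_{ij}$ of differential operators on $E_\xi$, whose symbols are vector fields $\xi_{ij}$ representing $\xi$. The obstruction to extending $s$ is the class of $\theta_{ij}(s)$ in $H^1(E_\xi)$.

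We can also compute this obstruction from local lifts of $\omega_\eps$ that extend $s$. This shows that it is the image of $\frac{d}{d\eps}(\xi_\eps\cdot\omega_\eps)|_{\eps=0}\in H^1(\OO_C)$. Up to sign, $B(s,t)$ is therefore the class of $\theta_{ij}(s)\wedge t$ in $H^1(K_C)$. We conclude by the Leibniz rule $\theta_{ij}(\varphi s)=\varphi\,\theta_{ij}(s)+\xi_{ij}(\varphi)s$.
\end{proof}

The following property of an arc in $\mathfrak H$ will separate nodal covers from smooth ones. It is preserved by base changes $t\mapsto t^a$.

\begin{definition}
Let $Z(t)=t^\nu Z_\nu+\cdots$, with $\nu\geq1$ and $Z_\nu\neq0$, be a holomorphic arc in $\mathfrak H$ centered at $W$. We call it \emph{slow} if there is a subspace $W'\subset W$ of codimension at most $d/20$ such that $Z(t)(W',W)=O(t^{2\nu+1})$.
\end{definition}

\section{The smooth case}\label{sec:smooth}

In this section $\Delta\subset\TT$ is an irreducible germ of hypersurface, and $f\colon C\to D$ is a very general point of $\Delta$. For each mapping class of the covering surface, the points of $\TT$ where it is realized by an automorphism form an analytic set. There are countably many such sets. Hence every automorphism of $C$ persists along $\Delta$, and it fixes the pullback of the tangent space $T\Delta\subset H^1(T_D)$ pointwise.

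In the next three lemmas we fix $0\neq\xi\in H^1(T_D)$ and a subspace $W'\subset W$, of codimension $\delta\leq d/20$, such that $\xi\cdot W'=0$. We write $E=E_\xi$ and $\kappa=g+\delta$, so that $\kappa\leq n/10$.

\begin{lemma}\label{lem:double}
There is a double cover $\pi\colon C\to Y$ onto a curve of genus $\gamma\leq\kappa/2$.
\end{lemma}
\begin{proof}
We first find a line bundle $A$ and a number $\kappa'\le\kappa$ such that $a=\deg A$ and $r=h^0(A)-1$ satisfy
\begin{equation}\label{eq:A}
2r\geq a-\kappa',\qquad \max\{9,4\kappa'\}\leq a\leq n-1 .
\end{equation}
Suppose that $E$ is semistable. Since $h^0(E)\geq n+1-\kappa$, some nonzero section vanishes at $\lfloor (n-\kappa)/2\rfloor$ points. Let $A$ be the line subbundle that it generates. We have $h^0(A)+h^0(K_C\otimes A^{-1})\geq n+1-\kappa$, and Riemann--Roch gives \eqref{eq:A} with $\kappa'=\kappa$.

Suppose that $E$ is unstable. Let $A=f^*A_D$ be its destabilizing quotient, with $\deg A_D=m$ as in Remark \ref{rmk:stability}. Write $f_*\OO_C=\OO_D\oplus U$, where $U$ is self-dual of rank $d-1$. The forms in $W'$ lift to sections of $E$ of trace zero, so
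\[
h^0(U\otimes A_D)+h^0(U\otimes K_D\otimes A_D^{-1})\geq(d-1)(g-1)-\delta .
\]
By Riemann--Roch, $2h^0(U\otimes A_D)\geq(d-1)m-\delta$. Since $h^0(A_D)\geq1$, we get \eqref{eq:A} with $\kappa'=m+\delta$.

Now $r\geq3a/8$, so the map defined by $|A|$ has degree at most two onto its image. If it were birational, Castelnuovo's general position argument \cite[Chapter III, \S2]{ACGH} and Clifford's theorem would give $3r\leq h^0(A^2)\leq a+1$, which is false. So it factors through a double cover $C\to Y$. The induced complete series on $Y$ has dimension $r$ and degree at most $a/2<2r$. It is nonspecial by Clifford's theorem, and thus $\gamma\leq a/2-r\leq\kappa/2$.
\end{proof}

Let $\tau$ be the involution of $C$ over $Y$. We denote its eigenspaces by superscripts $\pm$.

\begin{lemma}\label{lem:descends}
We have $g\leq3$, and $\tau$ descends to an involution $\bar\tau$ of $D$, which is bielliptic if $g=2$ and hyperelliptic if $g=3$. The class $\xi$ is anti-invariant, so that $\xi\notin T\Delta$, and $E$ is semistable.
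\end{lemma}
\begin{proof}
Harmonic Beltrami differentials identify $H^1(T_C)$ with the conjugate of $H^0(K_C^2)$, compatibly with $\tau$ and with \'etale pullback. Hence $\tau$ fixes pointwise the pullback of a hyperplane $Q\subset H^0(K_D^2)$. It therefore fixes the function field $k_Q\subset\CC(D)$ of the image of the map $D\to\PP^{3g-5}$ given by $Q$. By Riemann--Hurwitz, $\tau$ has fixed points, so it is not a deck transformation and $k_Q\neq\CC(D)$. This gives $4g-4\geq2(3g-5)$, that is, $g\leq3$.

If $g=3$, equality holds. Then $Q$ is base point free and maps $D$ two to one onto a rational normal curve. The quadratic extension $\CC(D)/k_Q$ is normal, so $\tau$ preserves it and induces the hyperelliptic involution.

If $g=2$, then $k_Q$ has index at most two in the field $\CC(x)$ of the hyperelliptic quotient, so $\tau$ preserves $\CC(x)$. If it acts trivially there, it preserves $\CC(D)$ as before. Otherwise the index is two, and a general element of $Q$ is a quadratic differential on $\PP^1$ with poles exactly at the six branch points. This differential is invariant, so $\tau$ permutes the branch points, and again it preserves $\CC(D)$.

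We can now write $\xi=\xi^++\xi^-$ in $H^1(T_D)$. Both summands kill $W'\cap H^0(K_C)^-$, which has dimension at least $n-\gamma-\kappa$. Suppose that $\xi^+\neq0$. Then $\tau$ acts on $E_{\xi^+}$, and these forms lift to anti-invariant sections. The wedge product of two such sections lies in $H^0(K_C)^+$, which has dimension $\gamma$. So one of these sections generates a line subbundle with at least $n-2\gamma-\kappa\geq n-2\kappa$ independent sections. This subbundle injects into $K_C$, and by Clifford's theorem its quotient has degree at most $4\kappa<d$. This contradicts Remark \ref{rmk:stability}.

Thus $\xi$ is anti-invariant. In genus two the hyperelliptic involution acts trivially on $H^1(T_D)$, so $\bar\tau$ is bielliptic. Finally, if $E$ were unstable, we would have $g=3$ and $m=1$, and $\xi$ would annihilate $H^0(K_D^2(-x))$ for some point $x$. But the annihilator of $\xi$ is $Q$, which is base point free.
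\end{proof}

From now on $\kappa\leq d/20+3$. Since $\xi$ is anti-invariant, $\tau$ acts on $E$ by the natural action on $\OO_C$ and by minus the natural action on $K_C$. This action is trivial on the fibers at the fixed points. Hence $E=\pi^*E_0$, where $E_0$ is semistable and $M=\det E_0$ has degree $n-1\geq d$. The sections of $E_0$ are the sections of $E$ with anti-invariant image in $H^0(K_C)$. For a divisor $F$ on $Y$ we have
\[
H^0(K_C^2(-\pi^*F))^-=H^0(K_Y\otimes M(-F)).
\]
As $\xi$ annihilates all invariant quadratic differentials, Remark \ref{rmk:stability} shows that for effective $F$
\begin{equation}\label{eq:support}
\langle\xi,H^0(K_Y\otimes M(-F))\rangle=0\quad\Longrightarrow\quad 2\deg F\geq n-1 .
\end{equation}

\begin{lemma}\label{lem:second}
No arc in $\TT$ with tangent vector $\xi$ satisfies $Z(\eps)(W',W)=O(\eps^3)$.
\end{lemma}
\begin{proof}
Suppose that there is one. The preimage $V\subset H^0(E_0)$ of $W'$ has codimension at most $\kappa$, and $B(V,H^0(E_0))=0$. Let $\Phi$ be a general effective divisor of degree $\gamma+1$ on $Y$. It is nonspecial, and it is the polar divisor of a function $\varphi$. We have $\operatorname{div}(d\varphi)=R-2\Phi$, with $R$ effective of degree $4\gamma$. The space
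\[
V_2=\{s\in H^0(E_0(-2\Phi)) : s,\varphi s,\varphi^2s\in V\}
\]
has codimension at most $3\kappa$ in $H^0(E_0(-2\Phi))$.

The bundle $E_0(-2\Phi)$ is semistable of slope at least $d/2-\kappa-2>8\kappa$. So any divisor of degree $2\kappa$ imposes $4\kappa$ conditions on its sections, and the sections of any line subbundle have codimension more than $3\kappa$. Therefore $V_2$ generates this bundle generically, and the common zero divisor $F$ of its elements has degree less than $2\kappa$. A general $s\in V_2$ vanishes exactly on $F$, and it gives an exact sequence
\[
0\lra\OO_Y(2\Phi+F)\lra E_0\overset{s\wedge}{\lra}N\lra0,\qquad N=M(-2\Phi-F).
\]
Since $H^1(\OO_Y(\Phi+F))=0$, the products $s\wedge t$ with $t\in H^0(E_0(-\Phi))$ fill $H^0(N(-\Phi))$. We apply Lemma \ref{lem:gauss} to $(s,t)$ and to $(\varphi s,t)$, and we find that $\xi$ annihilates
\[
d\varphi\cdot\big(H^0(N(-\Phi))+\varphi H^0(N(-\Phi))\big)=d\varphi\cdot H^0(N)=H^0(K_Y\otimes M(-R-F)).
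\]
The first equality is the base point free pencil trick, since $H^1(N(-2\Phi))=0$ for degree reasons. But $2\deg(R+F)<8\kappa<n-1$, against \eqref{eq:support}.
\end{proof}

\begin{proposition}\label{prop:smooth}
Assume that $f$ is not an abelian Galois cover of a genus two curve. Then $\per$ maps a neighborhood of a very general point of $\Delta$ onto a submanifold $X\subset\mathfrak H$ of dimension $3g-3$, and it is an immersion on $\Delta$ there. There is no slow arc in $X$ centered at the image point. Moreover, one of the following holds at that point.
\begin{enumerate}
\item The map to $X$ is a local isomorphism, and the tangent space $TX$ is spanned by forms of rank at most $d$.
\item The map to $X$ is a double cover ramified along $\Delta$, and $TX$ is not spanned by forms of rank at most $d$. In this case $g=3$ and $C$ is hyperelliptic.
\end{enumerate}
\end{proposition}
\begin{proof}
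Suppose first that $d\per$ is injective. The Schiffer variations span $H^1(T_D)$, and the one at $x$ kills the forms that vanish on $f^{-1}(x)$. This gives (1). A slow arc would lift to an arc $t^\nu\xi+\dots+t^{2\nu}\xi'+\cdots$ in local coordinates on $\TT$. The coefficients of $t^\nu$ and $t^{2\nu}$ in its image are the coefficients of $\eps$ and $\eps^2$ in the image of $\eps\xi+\eps^2\xi'$. This contradicts Lemma \ref{lem:second}.

Suppose now that $d\per(\xi)=0$ for some $\xi\neq0$. The lemmas apply with $\delta=0$, so $g\leq3$ and $\gamma\leq1$. If $g=2$, then $f$ is the pullback of the isogeny of elliptic curves $Y\to D/\bar\tau$. So it is bielliptic and abelian, which we have excluded. Hence $g=3$. The invariant forms on $C$ have trace zero, so $\xi$ kills them. Being anti-invariant, $\xi$ then kills all of $H^0(K_C)$. By Noether's theorem $C$ is hyperelliptic, and $\gamma=0$ by the Castelnuovo--Severi inequality.

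Choose local coordinates $(v,w)$ on $\TT$ in which $\Delta=\{w=0\}$ and $\bar\tau$ acts by $w\mapsto-w$. Since $\tau$ acts as $-1$ on $\Lambda$, we can write $\per(v,w)=\bar\per(v,w^2)$. Let $A$ be the derivative of $\bar\per$ in its last variable. We claim that
\begin{equation}\label{eq:rank}
\operatorname{rank}\big(A+d\per(\xi')\big)>d\qquad\text{for every }\xi'\in T\Delta .
\end{equation}
By Lemma \ref{lem:descends}, $d\per(\xi')$ has rank greater than $d/20$ for $0\neq\xi'\in T\Delta$. So the claim implies that $\bar\per$ is an immersion and that (2) holds. It also implies that $TX$ has no nonzero vector of rank at most $d/20$, which excludes slow arcs.

To prove the claim, take $\xi=\partial/\partial w$ and the arc $(v,w)=(\eps^2\xi',\eps)$. Let $r$ be the rank of the corresponding form $B$. On the preimage of $W$, which has codimension three in $H^0(E)$, this form is induced by $2(A+d\per(\xi'))$. So it is enough to show that $r>d+6$.

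We have $Y=\PP^1$, with coordinate $z$, and $E_0=\OO(d)^{\oplus2}$. Thus $H^0(E)=P_d$, where $P_j$ is the space of pairs of polynomials of degree at most $j$. By Lemma \ref{lem:gauss},
\[
\Omega(s,t):=B(zs,t)-B(s,zt)=\pm\langle\xi,dz\cdot(s\wedge t)\rangle\qquad\text{for }s,t\in P_{d-1}.
\]
The form $\Omega$ is nondegenerate on $P_{d-1}$. Indeed, a nonzero entry of a vector in its kernel would define a divisor of degree $d-1$ that violates \eqref{eq:support}. Hence $\Omega$ has rank at least $2d-4$ on $P_{d-2}$. On this subspace we also have $\Omega(zs,t)=\Omega(s,zt)$, that is,
\[
B(z^2s,t)-2B(zs,zt)+B(s,z^2t)=0 .
\]
So the image of the map $P_{d-2}\to(P_d/\operatorname{Ker}B)^{\oplus3}$, $s\mapsto(s,zs,z^2s)$, is isotropic for a nondegenerate symmetric form, and it has dimension at most $3r/2$. Since $\Omega$ factors through this image, we get $r\geq(4d-8)/3>d+6$.
\end{proof}

\section{The nodal case}\label{sec:nodal}

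Let $D_0$ be a stable curve with one node, and fix local coordinates $x,y$ on its two branches. Let $D_t$ be the \emph{plumbing family} $xy=t^e$, which is a product away from a neighborhood of the node, and let $c$ be its vanishing cycle. Take a cover $f$ of a smooth fiber, with degrees $e_1,\dots,e_k$ over $c$ that all divide $e$. It extends to a family $C_t\to D_t$, given near the $i$-th node by
\[
x_iy_i=t^{e/e_i},\qquad x=x_i^{e_i},\qquad y=y_i^{e_i}.
\]
We write $\widetilde C\to\widetilde D$ for the induced cover of the normalizations at $t=0$, and $p_i,q_i\in\widetilde C$ for the points $x_i=0$ and $y_i=0$. All components of $\widetilde C$ have positive genus.

\begin{proposition}\label{prop:nodal}
Suppose that $N_c=0$, and that the limit of the Prym varieties is a polarized abelian subvariety of the Jacobian of some smooth connected curve. Then the periods of the family form a slow arc.
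\end{proposition}

We start with a standard plumbing computation, compare \cite[Chapter III]{Fay}. Let $W_0\subset H^0(K_{\widetilde C})$ be the space of forms of trace zero. By Lemma \ref{lem:graph}, it has dimension $n-g$. For $\omega\in W_0$, let
\[
\sum_{j\geq1}a_{ij}(\omega)x_i^j,\qquad\sum_{j\geq1}b_{ij}(\omega)y_i^j
\]
be its primitives at $p_i$ and $q_i$, which we denote collectively by $F$. Let $\chi$ be a cutoff function, pulled back from $\widetilde D$, that equals one near these points. Then $\hat\omega=\omega-d(\chi F)$ is closed, has trace zero, and vanishes near the nodes. So it defines a class in $\Lambda_\CC$ that does not depend on $t$. The map $\omega\mapsto\hat\omega$ preserves the bilinear and the Hermitian intersection forms, and so it realizes $W_0$ as a point of $\mathfrak H$.

For dimension reasons, $W_0$ is the whole space of trace zero sections of the dualizing sheaf of $C_0$. Thus each $\eta\in W_0$ extends to a holomorphic family $\eta_t$ of trace zero forms. Near the $i$-th node,
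\[
\eta_t=\Big(r_i(t)+\sum_{j\geq1}j\,a_{ij}(\eta_t)x_i^j-\sum_{j\geq1}j\,b_{ij}(\eta_t)y_i^j\Big)\frac{dx_i}{x_i},
\]
with coefficients holomorphic in $t$. By Stokes' theorem, $\int_{C_t}\hat\omega\wedge\eta_t$ is a nonzero constant times
\begin{equation}\label{eq:plumbing}
\Psi_t(\omega,\eta)=\sum_{i=1}^k\sum_{j\geq1}j\,t^{je/e_i}\big(a_{ij}(\omega)b_{ij}(\eta_t)+b_{ij}(\omega)a_{ij}(\eta_t)\big).
\end{equation}
The pairing of the $\eta_t$ with the conjugates of the $\hat\omega$ is holomorphic in $t$ and nondegenerate at $t=0$. So the periods form an arc $Z(t)$ centered at $W_0$. It agrees with $\Psi_t$ up to an invertible holomorphic change of the second argument.

\begin{lemma}\label{lem:few}
Under the hypotheses of Proposition \ref{prop:nodal}, we have $k\leq d/160$.
\end{lemma}
\begin{proof}
Suppose not. By Lemma \ref{lem:graph}, more than $d/320$ components of $\widetilde C$ lie over one component $D_1$ of $\widetilde D$, of genus $h\geq1$. More than $d/640$ of them have degree at most $640$. Among these we can choose $m>7\cdot10^9$ disjoint pairs of components of equal degree.

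For each pair, take the difference of the two pullback maps on compactly supported cohomology, away from the nodes. It lands in $\Lambda$. It factors through $H^1(D_1,\ZZ)$, because the span of the $c_i$ meets $\Lambda$ trivially. It also sends holomorphic forms to $W_0$. We obtain $m$ homomorphisms from $JD_1$ to the limit Prym variety, with mutually orthogonal images. Each of them pulls back the polarization to $\mu\Theta$ for some $\mu\leq1280$, where $\Theta$ is the theta divisor of $JD_1$.

Let $\Gamma$ be a smooth curve whose Jacobian contains the limit. Dualizing, we get maps $\alpha_1,\dots,\alpha_m\colon\Gamma\to JD_1$ with $\deg\alpha_l^*\Theta\leq1280h$, whose joint image generates $(JD_1)^m$. So the normalization $\Gamma'$ of this joint image has genus at least $mh$.

By the Matsusaka--Ran inequality, a curve that generates $JD_1$ has degree at least $h$. Hence $\alpha_1$ has degree at most $1280<2^{11}$ onto its image. Every proper enlargement of a subfield of $\CC(\Gamma)$ at least halves its index, so eleven of the $\alpha_l$ already generate $\CC(\Gamma')$. The sum of the pullbacks of $3\Theta$ by these maps is a birationally very ample divisor on $\Gamma'$, of degree $b\leq42240h$. Its linear system has dimension $r\geq h$, as one sees by moving the summand $\alpha_1^*(\Theta_a+\Theta_{-a})$ with $a\in JD_1$. Castelnuovo's bound now gives $mh\leq b^2/r<2\cdot10^9h$, a contradiction.
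\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nodal}]
Let $e_1$ be the largest of the $e_i$, so that $e_1\geq160$, and put $\mu=e/e_1$. The conditions $a_{ij}(\omega)=b_{ij}(\omega)=0$, for all $i$ and all $j\leq4$, define a subspace $W'\subset W_0$ of codimension at most $8k\leq d/20$. By \eqref{eq:plumbing}, we have $\Psi_t(W',W_0)=O(t^{5\mu})$. It remains to show that $\Psi_t$ has order at most $2\mu$.

Let $X\ni p_1$ and $X'\ni q_1$ be the components of $\widetilde C$ that meet at the first node. Take forms $\omega$ on $X$ and $\eta$ on $X'$. Extend them by zero, and subtract pullbacks from $\widetilde D$ to make their traces zero. At the nodes with $e_i=e_1$, this subtraction does not change the coefficients with $j\leq2$.

If $X\neq X'$ meet at only one node, the coefficient of $t^\mu$ in $\Psi_t(\omega,\eta)$ is $a_{11}(\omega)b_{11}(\eta)$. If $X=X'$, then $k=1$ by Lemma \ref{lem:graph}, and the coefficient of $t^\mu$ in $\Psi_t(\omega,\omega)$ is $2a_{11}(\omega)b_{11}(\omega)$. Both are nonzero for general forms.

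The remaining case is a cycle of length two, with $p_1,q_2\in X$ and $q_1,p_2\in X'$. Here both components have genus at least two, and the coefficient of $t^\mu$ is
\[
a_{11}(\omega)b_{11}(\eta)+b_{21}(\omega)a_{21}(\eta).
\]
Suppose that it always vanishes. Then $b_{21}=\lambda a_{11}$ on $X$ and $a_{21}=\lambda'b_{11}$ on $X'$, with $\lambda\lambda'=-1$. So both components are hyperelliptic, and on each of them the two points are conjugate. Choose $\omega$ and $\eta$ with simple zeros at these points. They are anti-invariant under the hyperelliptic involutions, and this gives $b_{22}(\omega)=-\lambda^2a_{12}(\omega)$ and $a_{22}(\eta)=-\lambda'^2b_{12}(\eta)$. The coefficient of $t^{2\mu}$ is then $4a_{12}(\omega)b_{12}(\eta)\neq0$.
\end{proof}

\section{The abelian case in genus two}\label{sec:abelian}

The covers excluded from Proposition \ref{prop:smooth} can be handled directly. The recovery of the dihedral group and of the quotient curve below follows \cite[Proposition 2.1]{BNOS} and \cite[Section 2]{Sh}. We then conclude with a self-intersection number.

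\begin{proposition}\label{prop:abelian}
Two abelian \'etale covers of genus two curves, of degree $d>36$, are isomorphic if their polarized Prym varieties are.
\end{proposition}
\begin{proof}
Let $f\colon C\to D$ have group $G$. The hyperelliptic involution lifts to $C$, and each lift $j$ is an involution that inverts $G$. The elements of $G$ and the maps $-j$ act trivially on $\Lambda^*/\Lambda$. Conversely, a Hodge isometry of $\Lambda$ with this property extends to $H_1(C,\ZZ)$ by the identity on $\Lambda^\perp$, so by Lemma \ref{lem:torelli} it is one of these maps. Every nontrivial character of $G$ occurs twice in $\Lambda_\CC$, and in particular $G$ acts faithfully.

Let $f'\colon C'\to D'$ be a second cover, with group $G'$, and identify the two Prym varieties. Since $d>16$, the groups $G$ and $G'$ are generated by their elements of order greater than two. By the previous paragraph, these elements correspond bijectively, say $\sigma\leftrightarrow\sigma'$. Fix a lift $j$ with a fixed point. As it does not commute with such a $\sigma$, it corresponds to a lift $j'$.

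The quotients $q\colon C\to Y=C/j$ and $q'\colon C'\to Y'=C'/j'$ have the same genus, so both are ramified. Hence $\Lambda^j=q^*H_1(Y,\ZZ)=q'^*H_1(Y',\ZZ)$. By Torelli's theorem, we can identify $Y$ with $Y'$ so that $\sigma+\sigma^{-1}$ and $\sigma'+\sigma'^{-1}$ induce the same self-adjoint endomorphism $\beta$ of $H_1(Y,\ZZ)$, for every $\sigma$.

Since $\sigma^2\neq1$, the map $(q,q\sigma)\colon C\to Y\times Y$ is birational onto a curve $\Gamma$ of bidegree $(2,2)$, which induces $\beta$. The analogous curve $\Gamma'$ is numerically equivalent to $\Gamma$. Summing over the characters of $G$, we find
\[
\Gamma\cdot\Gamma'=\Gamma^2=8-\operatorname{tr}(\beta^2)\leq8-\sum_{\chi^2\neq1}\big(\chi(\sigma)+\chi(\sigma)^{-1}\big)^2\leq72-2d<0 .
\]
So $\Gamma=\Gamma'$, and there is an isomorphism $\psi\colon C\to C'$ with $q'\psi=q$ and $q'\sigma'\psi=q\sigma$. Then $\psi^{-1}\sigma'\psi$ is $\sigma$ or $j\sigma$, and it must be $\sigma$ because of its order. The condition $q'\psi=q$ determines $\psi$ up to $j$, independently of $\sigma$. Therefore $\psi$ conjugates $G$ to $G'$.
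\end{proof}

\begin{remark}
For a cyclic group of odd order the computation gives $\Gamma^2=12-2d$, so the argument proves injectivity for all odd $d\geq7$. This includes the prime powers for which \cite{BNOS} obtains generic injectivity. For $d=7$ it disagrees with the degree $10$ stated in \cite{LO7}. Nothing below depends on this remark.
\end{remark}

\section{Recovering the base curve}

\begin{proposition}\label{prop:royden}
Assume that $\RR$ does not parametrize abelian covers of genus two curves. Consider the locus in $\RR\times\RR$ of pairs with isomorphic polarized Prym varieties, and let $\mathcal Z$ be a component that dominates the first factor. Then there are covers $f,f'$ of $\Sigma$ and an isometry $u\colon\Lambda_f\to\Lambda_{f'}$ with the following properties.
\begin{enumerate}
\item A general point of $\mathcal Z$ is obtained from $f$ and $f'$ by giving $\Sigma$ one complex structure.
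\item The map $u$ is a Hodge isometry at every point of $\TT$.
\item We have $uN_c=N'_cu$ for every $c$, where $N'_c$ is the operator attached to $f'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\HH$ be a finite cover of $\RR$ which is the quotient of $\TT$ by a torsion free subgroup of the mapping class group. We choose it so that it carries a family of covers, with a level structure on the Prym varieties. We replace $\mathcal Z$ with a component of its preimage in $\HH\times\HH$. By Proposition \ref{prop:smooth} the Prym map is generically finite, so both projections of $\mathcal Z$ are dominant and generically finite. Let $S$ and $S'$ be the normalizations of the first and of the second factor in $\CC(\mathcal Z)$. They are birational to each other.

We claim that, at the generic point of any prime divisor $E\subset S$, the second projection $S\dashrightarrow\HH$ is regular and the first projection $S\to\HH$ is \'etale. Take a very general point $x\in E$. Its image under the first projection is a very general point of a divisor, so Proposition \ref{prop:smooth} provides a submanifold $X\subset\mathfrak H$. It also shows that the Prym map is generically finite on $E$.

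The second projection gives a rational map $\phi\colon S\dashrightarrow\overline{\mathcal M}_g$, which is regular at $x$. Along an arc through $x$, the second covers degenerate to a cover of the stable curve $\phi(x)$. If $\widetilde C\to\widetilde D$ is its normalization, the Prym variety at $x$ is isogenous to $J\widetilde C/J\widetilde D$. For a given stable curve there are finitely many such covers, and hence countably many such polarized abelian varieties. It follows that $\phi$ is generically finite on $E$. So the image of $E$ is a divisor, and $\phi(x)$ has at most one node.

Suppose that it has a node. Then $x$ is isolated in its fiber, so $\phi$ restricts to a finite surjective map between neighborhoods of $x$ and of $\phi(x)$. After a base change, the plumbing family of $\phi(x)$ lifts to an arc through $x$. Along this arc the second covers form a family as in Section \ref{sec:nodal}. Their Prym varieties are those of the first covers, which remain smooth. So the hypotheses of Proposition \ref{prop:nodal} hold, and we get a slow arc in $X$. This contradicts Proposition \ref{prop:smooth}.

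Thus $\phi(x)\in\mathcal M_g$. Since $\HH\to\mathcal M_g$ is finite, the second projection is regular at $x$, and it sends $x$ to a very general point of a divisor. Proposition \ref{prop:smooth} gives a second submanifold $X'$. Once the lattices are identified, $X$ and $X'$ both contain the image of a neighborhood of $x$, so their germs coincide. The rank condition shows that the same case of Proposition \ref{prop:smooth} occurs on both sides. In case (1), $\mathcal Z$ is locally the graph of an isomorphism. In case (2), the two double covers of $X$ are both branched along the image of $E$, so each local branch of $\mathcal Z$ is the graph of an isomorphism. Near $x$, the variety $S$ is the normalization of $\mathcal Z$, and the claim follows.

By purity of the branch locus, $S\to\HH$ is \'etale, so $S$ has universal cover $\TT$. By symmetry, so does $S'$. The birational map $S\dashrightarrow S'$ is regular outside a subset of codimension at least two. The complement in $\TT$ of the preimage of this subset is simply connected, so on it the map lifts to a holomorphic map to $\TT$. Since $\TT$ is Stein, the lift extends to all of $\TT$. The same applies to the inverse map, and we obtain a biholomorphism of $\TT$.

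Royden's theorem \cite{Ro} states that, for $g\geq2$, every biholomorphism of $\TT$ is induced by a mapping class. Changing the marking of the second cover by this class gives (1). The two families of Prym varieties are isomorphic over $S$. This gives an isometry $u$ as in (2), which commutes with the monodromy of $\pi_1(S)$. That group contains a power of every Dehn twist, and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
Abelian covers in genus two are covered by Proposition \ref{prop:abelian}. In the other cases, a pair with isomorphic Prym varieties and general first member is a general point of one of the components $\mathcal Z$. Proposition \ref{prop:royden}(1) then shows that the base curves are isomorphic.
\end{proof}

\section{Recovering the cover}

Let $f,f',u$ be as in Proposition \ref{prop:royden}. To prove generic injectivity, we have to show that $f$ and $f'$ define the same point of $\RR$ for every complex structure on $\Sigma$.

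Suppose that $f_*$ and $f'_*$ are surjective. By \eqref{eq:disc}, the isometry $u$ induces a symplectic automorphism $\bar u$ of $H/dH$. It is enough to show that $\bar u=\pm1$. Indeed, in that case $z\mapsto u(\bar z)\pm\frac1df'^*f_*z$ is an integral Hodge isometry, and Lemma \ref{lem:torelli} applies.

\begin{proof}[Proof of Theorem B(1)]
Let $\rho,\rho'$ be the monodromies, and let $c$ denote a nonseparating simple closed curve. Every line in $H/dH$ is spanned by such a curve. If $\rho(c)$ is a $d$-cycle, then $N_c=0$.

Suppose first that the covers are cyclic, given by $\lambda,\lambda'\colon H/dH\to\ZZ/d\ZZ$. By Proposition \ref{prop:abelian}, we can assume $g\geq3$. If $\lambda(c)=0$ and $\lambda$ is nontrivial on $\Sigma\setminus c$, then $N_c\neq0$ by Lemma \ref{lem:graph}, and so $\lambda'(c)=0$. These curves account for all lines in $\operatorname{Ker}\lambda$ but one. Hence $\operatorname{Ker}\lambda=\operatorname{Ker}\lambda'$, and the covers agree.

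Suppose now that the covers are not cyclic. As $d$ is prime, $f_*$ and $f'_*$ are surjective. By Lemma \ref{lem:graph}, we have $N_c=0$ exactly when $\rho(c)$ is a $d$-cycle, and likewise for $f'$. So if $\rho(c)$ is not a $d$-cycle, then neither is $\rho'(c)$, and both have order dividing $e=(d-1)!$. The map $u$ intertwines $1+eN_c$ and $1+eN'_c$. Thus $\bar u$ commutes with a nontrivial transvection along $c$, which means that $c$ lies in one of the eigenspaces $H^\pm=\operatorname{Ker}(\bar u\mp1)$.

Assume that $\bar u\neq\pm1$. Choose a simple loop $b$ with class outside $H^+\cup H^-$, so that $\rho(b)$ is a $d$-cycle. Let $a$ be a simple loop that meets $b$ only at the base point, transversally. The loops $ab^i$, for $0\leq i<d$, are homotopic to simple ones, and each of $H^\pm$ contains at most one of their classes. So at most two of the permutations $\rho(ab^i)$ have fixed points. On the other hand, each sheet is fixed by exactly one of them.

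If two exponents $i_1\neq i_2$ occur, their fixed sets $F_1,F_2$ partition the sheets. Then $\rho(b)^{i_1}F_1=\rho(a)^{-1}F_1$ is the complement of $\rho(a)^{-1}F_2=\rho(b)^{i_2}F_2$, so it equals $\rho(b)^{i_2}F_1$. This is impossible, since $\rho(b)^{i_1-i_2}$ is a $d$-cycle. So only one exponent occurs, and $\rho(a)$ is a power of $\rho(b)$. The loops $a$ generate $\pi_1(\Sigma)$, and so $f$ is cyclic, a contradiction.
\end{proof}

For arbitrary $d$, call a nonseparating simple closed curve $c$ \emph{good} for $f$ if the following two conditions hold: the permutation $\rho(c)$ has at least three cycles, whose lengths have greatest common divisor one, and $\rho(\pi_1(\Sigma\setminus c))$ contains $A_d$. Fix a chain of $2g$ simple closed curves on $\Sigma$ that form a basis of $H$, with consecutive curves meeting once. Call $f$ \emph{good} if all the curves of the chain are good for $f$.

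\begin{proposition}\label{prop:criterion}
If more than half of the isomorphism classes of covers of $\Sigma$ of a given topological type are good, then the Prym map is generically injective on the corresponding component.
\end{proposition}
\begin{proof}
The covers of the given type form one orbit of the mapping class group. By averaging over a finite quotient of this group, we find a translate of the chain whose curves are good for both $f$ and $f'$. Let $c$ be one of these curves. Over $\Sigma\setminus c$ both covers are connected and have no nontrivial abelian subcover. So they are surjective on homology there, and likewise over $\Sigma$.

We claim that the map $\Lambda\to\ZZ^k$, $z\mapsto(\langle z,c_i\rangle)_i$, has image $L=\{v:\sum v_i=0\}$. By connectedness, every $v\in L$ is realized by a cycle $z$ on $C$. Then $f_*z$ is orthogonal to $c$, so it can be cancelled by a cycle lying over $\Sigma\setminus c$. This proves the claim. The form $\langle z,N_cz\rangle$ descends to the positive definite form $\sum v_i^2/e_i$ on $L$. Hence $u$ induces an isometry from $L$ to the analogous lattice for $f'$.

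The roots, that is, the differences of two distinct coordinate vectors, are determined by this form. They are the nonzero vectors of $L$ that are not a sum of two nonzero vectors with nonnegative product. Indeed, from any other nonzero vector one can split off a root whose signs agree with it. Conversely, if a root is $v+v'$, then $v_iv'_i\leq0$ for all $i$, and equality for all $i$ forces $v=0$ or $v'=0$.

So the isometry is an automorphism of the root system $A_{k-1}$, that is, a permutation of the coordinates times a sign $\epsilon_c$. After renumbering, $u(\bar c_i)=\epsilon_c\bar c_i'$. The norms $1/e_i+1/e_j$ of the roots determine the $e_i$, because $k\geq3$, and so $e_i=e'_i$. Therefore $\bar u(e_ic)=\epsilon_ce_ic$ for all $i$, and $\bar u(c)=\epsilon_cc$. Since $\bar u$ is symplectic, consecutive curves of the chain have the same sign. Thus $\bar u=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem B(2)]
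We show that a uniformly random homomorphism $\rho\colon\pi_1(\Sigma)\to S_d$ is good with probability tending to one. For $s\geq1$, put $F_s=\sum_\chi\chi/\chi(1)^s$, where $\chi$ runs over the irreducible characters of $S_d$. By Frobenius' formula, the commutator of a uniformly random pair has density $F_1$ with respect to the uniform measure. Similarly, the images $(\alpha,\beta)$ under $\rho$ of the two standard generators of a handle have density at most $F_{2g-3}([\alpha,\beta])$.

By \cite[Theorem 1.1]{LS}, the sum $\sum_{\chi(1)>1}\chi(1)^{-2}$ tends to zero. So $F_1$ is bounded in $L^2$, and $F_{2g-3}-1-\operatorname{sgn}$ tends to zero in $L^2$. By Cauchy--Schwarz, an event that has probability $\epsilon$ for a uniform pair has probability at most $2\epsilon+o(1)$ for $(\alpha,\beta)$.

With probability tending to one, a uniform pair generates a group containing $A_d$ \cite{Di}, and a uniform permutation has at least three cycles. For a prime $\ell$ dividing $d$, all its cycle lengths are divisible by $\ell$ with probability
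\[
\prod_{i=1}^{d/\ell}\Big(1-\frac{\ell-1}{i\ell}\Big)=O(d^{-1/2}),
\]
and there are at most $\log_2d$ such primes. Each curve of the chain is a standard generator of one handle and is disjoint from a second handle. So $\rho$ is good, and in particular transitive, with probability $1-o(1)$.

It follows that the types in which at most half of the covers are good have total probability $o(1)$. Each subgroup of index $d$ corresponds to $(d-1)!$ transitive homomorphisms, so Proposition \ref{prop:criterion} gives the result.
\end{proof}

\end{document}
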